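\documentclass{amsart}
\usepackage{amsmath,amsthm}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\def\a{{\alpha}}
\def\b{{\beta}}
\def\l{{\lambda}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\CP{{\mathcal P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}

\title[Negative curves and Harbourne constants]
{Negative curves on rational surfaces and Harbourne constants of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every power of two $M$, a smooth irreducible curve of self-intersection $-M^3$ is
constructed on a surface obtained from the complex projective plane by $7M$ blow-ups.
The curve arises from iterating the symmetric map $(x,y)\mapsto (x+y,xy)$ and unfolding
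the result by a power substitution. It follows that the Harbourne constant of the plane is
$-\infty$, even if only irreducible curves with ordinary singularities are admitted.
\end{abstract}

\maketitle

\section{Introduction}

The Harbourne constant measures how negative a plane curve can become, per point, when
points of the plane are blown up. We work over $\CC$. Let $C\subset\PP^2$ be a reduced
curve of degree $d$, let $\CP=\{p_1,\ldots,p_s\}$ be a set of $s \ge 1$ distinct points, and let
$m_i$ be the multiplicity of $C$ at $p_i$. Put
\begin{equation}\label{HCP}
   H(C,\CP):=\frac1s\Big(d^2-\sum_{i=1}^s m_i^2\Big).
\end{equation}
The expression in parentheses is the self-intersection of the strict transform of $C$ on the
blow-up of $\CP$. The Harbourne constant $H(\PP^2)$ is the infimum of \eqref{HCP} over all
$C$ and $\CP$. We write $H_{\rm irr}(\PP^2)$ for the infimum over irreducible $C$.

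These numbers were introduced in \cite{BDH} as an approach to the bounded negativity
conjecture, which asserts that on each smooth complex projective surface the
self-intersections of reduced curves are bounded below (cf. \cite{BHK}). If $H(\PP^2)$ were
finite, the conjecture would hold on every blow-up of the plane at $s$ distinct points, with
a bound linear in $s$. Whether $H(\PP^2)$ and $H_{\rm irr}(\PP^2)$ are finite is a problem
raised in \cite{BDH, H}.

The evidence pointed to a small finite value. For unions of lines, \eqref{HCP} is at least
$-4$, and Wiman's arrangement gives $-225/67$ \cite{BDH}. Roulleau \cite{R} found unions of
cubics for which \eqref{HCP} tends to $-4$. For curves with ordinary singularities, Pokora and
Ro\'e \cite{PR} obtained values tending to $-25/7$. Among irreducible curves, rational nodal
curves give values tending to $-2$, and \cite{DHS, H} record no example that reaches $-2$.
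These are the best results that we are aware of in characteristic zero. In positive
characteristic bounded negativity itself fails on rational surfaces \cite{CD}.

We prove that
\begin{equation}\label{main}
   H(\PP^2)=H_{\rm irr}(\PP^2)=-\infty .
\end{equation}
More precisely, for every $s\ge 21$ there are an irreducible plane curve with only ordinary
singularities and $s$ distinct points such that
\begin{equation}\label{cubic}
   d^2-\sum_{i=1}^s m_i^2\le -\Big(\frac{s}{42}\Big)^3 .
\end{equation}
Thus no bound for the negativity can be linear, or even quadratic, in the number of points.
Our surfaces change with the curve, so the bounded negativity conjecture for a fixed surface
is not decided here.

The method has a parallel in cubature. In \cite{X}, Xu builds minimal cubature rules on the square
in two steps. A product Gaussian rule is first folded by the symmetric map
\begin{equation}\label{uv}
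   u=x+y,\qquad v=xy,
\end{equation}
as in \cite{K, SX}. The folded rule is then unfolded by a power substitution along the
boundary of its domain, which multiplies the nodes and keeps the rule extremal. We apply the
same map, and a different power substitution, to curves. Repeated pull-back by \eqref{uv} produces a curve of large
degree whose singularities lie on only two members of a pencil of hyperbolas. A power
substitution ramified at these two members then multiplies the negativity, and it allows the
singularities to be resolved by short chains of blow-ups.

Several ingredients have a history in algebraic geometry. Power maps were applied to line
arrangements by Hirzebruch \cite{Hi} and to Harbourne constants in \cite{PR}. Our folded
curves are curves of torsion points in a family of elliptic curves, as explained in Section 2.
Their behavior at the degenerate fibers is related to the blow-ups of the universal
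elliptic curve in \cite{BKK} and to the tent map description of Latt\`es maps in \cite{FR}.
None of these results is needed in the proofs.

Section 2 collects the facts on blow-ups and Puiseux series that we use, and introduces the
folding. The folded curves are studied in Section 3 and are unfolded into negative curves in
Section 4. The statements \eqref{main} and \eqref{cubic} are proved in Section 5.

\section{Preliminaries and background}

The material on surfaces below can be found in \cite[Chapter V]{Har}, and that on Puiseux
series in \cite[Chapter IV]{W}.

\subsection{Puiseux series}
Let $G\in\CC[x,\l]$ be monic in $x$, and let $c\in\{0,1,\infty\}$. The roots of $G$ can be
expanded in Puiseux series at $\l=c$. We denote their order by $\ord_c$, normalized by
$$
   \ord_0\l=\ord_1(1-\l)=\ord_\infty (1/\l)=1 .
$$
For $c=0,1$ all roots have nonnegative order, since $G$ is monic. Suppose that $G$ is
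irreducible, with function field $K$. Then the roots at $c$ fall into groups, one for each
place $P$ of $K$ over $c$. The size of the group is the ramification index $e_P$, and each of
its members has order $v_P(x)/e_P$, where $v_P$ is the normalized valuation at $P$.

We shall also use the Newton polygon of a quadratic $z^2-bz+a$. If
$\ord b\ge\frac12\ord a$, then both roots have order $\frac12\ord a$. Otherwise their orders
are $\ord b$ and $\ord a-\ord b$.

\subsection{Blow-ups and intersection numbers}
Let $C$ be a curve on a smooth projective surface with canonical class $\kappa$. Blowing up a
point at which $C$ has multiplicity $m$, and passing to the strict transform, lowers $C^2$ by
$m^2$ and raises $\kappa\cdot C$ by $m$. If $C$ is irreducible of geometric genus $g$, then
\begin{equation}\label{adjunction}
   C^2+\kappa\cdot C\ge 2g-2,
\end{equation}
with equality if and only if $C$ is smooth. A curve of bidegree $(a,b)$ on
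$\PP^1\times\PP^1$ has $C^2=2ab$ and $\kappa\cdot C=-2a-2b$.

Let $(z,w)$ be local coordinates at a point $p$. The \emph{chain along $z=0$} consists of
the points $p_1=p,p_2,\ldots$, where $p_{k+1}$ is the point at which the strict transform of
$\{z=0\}$ meets the exceptional curve of $p_k$. Local coordinates at $p_k$ are $(\zeta,w)$,
with $z=w^{k-1}\zeta$.

\begin{lem}\label{lem:chain}
Let $C$ be defined near $p$ by $\prod_i (z-z_i(w))=0$, where $z_i$ is a Puiseux series of
order $\nu_i\ge0$. Let $r\ge1$ be an integer, and assume that every $\nu_i$ smaller than $r$
is an integer. Then, for $1\le k\le r$, the strict transform of $C$ has multiplicity
$\#\{i:\nu_i\ge k\}$ at $p_k$.
\end{lem}

\begin{proof}
Substitute $z=w^{k-1}\zeta$ and remove from each factor the largest possible power of $w$. A
factor with $\nu_i\le k-1$ becomes a unit at $\zeta=w=0$. Every other factor has
$\nu_i\ge k$ by the assumption. It becomes $\zeta-w^{1-k}z_i(w)$, which vanishes to order
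exactly one at $\zeta=w=0$.
\end{proof}

\subsection{The folding}
With $u$ and $v$ as in \eqref{uv}, define a new point $(x',y')$ by
$$
   x'=1-\tfrac12 u,\qquad x'y'=1-v .
$$
This is the symmetric map followed by a birational change of coordinates. It sends the
hyperbola $xy=\l$ two-to-one onto the hyperbola $x'y'=1-\l$. In the coordinates $(x,\l)$ it
reads
\begin{equation}\label{fold}
   (x,\l)\mapsto(\phi_\l(x),1-\l),\qquad \phi_\l(x):=1-\frac12\Big(x+\frac{\l}{x}\Big).
\end{equation}
The preimages of $x'$ under $\phi_\l$ are the two roots of
\begin{equation}\label{quad}
   x^2-2(1-x')x+\l=0 .
\end{equation}

The function $\phi_\l$ is classical. It is the abscissa of the $2$-isogeny, or Landen
transformation, from the elliptic curve $\eta^2=x(x^2-2x+\l)$ to the curve with parameter
$1-\l$. The roots of the polynomials in the next section are therefore abscissas of points
whose order is a power of two. We shall work only with \eqref{quad}.

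\section{The folded curves}

We start from the diagonal $x=y$, that is, $x^2=\l$, and pull it back repeatedly by
\eqref{fold}. Let $D_n:=2^{n+1}$ and define
\begin{equation}\label{Gn}
   G_0(x,\l):=x^2-\l,\qquad G_{n+1}(x,\l):=(2x)^{D_n}G_n(\phi_\l(x),1-\l).
\end{equation}
For example, $G_1=x^4-4x^3+6\l x^2-4\l x+\l^2$. By induction, $G_n$ is a polynomial in $x$ and
$\l$, monic of degree $D_n$ in $x$, and
\begin{equation}\label{product}
   G_{n+1}(x,\l)=\prod_{x'}\big(x^2-2(1-x')x+\l\big),
\end{equation}
where $x'$ runs over the roots of $G_n(\cdot,1-\l)$, counted with multiplicity.

\begin{lem}\label{lem:infty}
Every root of $G_n$ at $\l=\infty$ has order $-\frac12$. Consequently, if
$G_n=\sum_{k=0}^{D_n}a_k(\l)x^{D_n-k}$, then $\deg a_k\le k/2$, with equality for $k=D_n$.
\end{lem}

\begin{proof}
The first claim is clear for $n=0$. If $\ord_\infty x'=-\frac12$, then the middle and constant
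coefficients in \eqref{quad} have orders $-\frac12$ and $-1$, so both roots have order
$-\frac12$. The second claim follows because $\pm a_k$ is the $k$-th elementary symmetric
function of the roots.
\end{proof}

At $\l=0$ and $\l=1$ the orders are spread out. As $x$ runs over the $D_n$ roots of $G_n$ at
the point in question, we form the multisets
$$
   A_n:=\{\ord_0 x\},\qquad B_n:=\big\{\min\{\tfrac12,\ord_1(1-x)\}\big\}.
$$

\begin{prop}\label{prop:orders}
Let $m\ge0$ and $M=2^m$.
\begin{enumerate}
\item $A_{2m}$ consists of the numbers $\frac{2j-1}{2M}$, $1\le j\le M$, each $2M$ times.
\item $B_{2m}$ consists of the numbers $\frac{j}{2M}$, $0\le j\le M$, where $0$ and $\frac12$
occur $M$ times and the others $2M$ times.
\item $A_{2m+1}$ consists of the numbers $\frac{j}{2M}$, $0\le j\le 2M$, where $0$ and $1$
occur $M$ times and the others $2M$ times.
\item $B_{2m+1}$ consists of the numbers $\frac{2j-1}{4M}$, $1\le j\le M$, each $4M$ times.
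\end{enumerate}
\end{prop}

\begin{proof}
The roots of $G_0$ are $\pm\sqrt\l$. Hence $A_0=\{\frac12,\frac12\}$ and $B_0=\{0,\frac12\}$,
which gives (1) and (2) for $m=0$. We claim that, as long as $A_n\subset[0,1]$,
\begin{equation}\label{tent}
   A_{n+1}=\{\b,\,1-\b:\b\in B_n\},\qquad
   B_{n+1}=\{\tfrac\a2,\,\tfrac\a2:\a\in A_n\}.
\end{equation}

Consider \eqref{product} at $\l=0$. There $x'$ is a root of $G_n$ at the parameter value $1$.
Let $\b\in B_n$ be the number attached to it. The constant term of \eqref{quad} has order one,
and the middle coefficient has the order of $1-x'$. The two roots therefore have orders $\b$
and $1-\b$, which proves the first identity.

At $\l=1$, the series $x'$ is a root of $G_n$ at the parameter value $0$, of some order
$\a\in A_n$. In terms of $z=1-x$, equation \eqref{quad} becomes
$$
   z^2-2x'z+\big(2x'-(1-\l)\big)=0 .
$$
If $\a<1$, then the middle and constant coefficients both have order $\a$, so both roots have
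order $\a/2$. If $\a=1$, then both coefficients have order at least one, so both roots have
order at least $\frac12$. In either case each root contributes $\a/2$ to $B_{n+1}$. This
proves \eqref{tent}.

By \eqref{tent}, statement (2) implies (3) and statement (1) implies (4). In turn, (4) and (3)
imply (1) and (2), respectively, with $2M$ in place of $M$.
\end{proof}

The same information shows that the curves do not split.

\begin{prop}\label{prop:irred}
The polynomial $G_n$ is irreducible for every $n$. If $n$ is even, then its function field
has an unramified place over $\l=1$.
\end{prop}

\begin{proof}
Clearly $G_0$ is irreducible. Assume that $G_n$ is irreducible, where $n=2m$ or $n=2m+1$, and
let $M=2^m$. Put $\mu=1-\l$, let $x'$ be a root of $G_n(\cdot,\mu)$, and let
$K=\CC(\mu,x')$. By Proposition \ref{prop:orders}, exactly $2M$ roots at $\mu=0$ have order
$1/(2M)$. Let $P$ be the place of $K$ belonging to one of them. Its ramification index is a
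multiple of $2M$ and is at most $2M$. Hence $v_P(\mu)=2M\ge 2$ and $v_P(x')=1$. The
discriminant of \eqref{quad} is four times
$$
   (1-x')^2-\l=x'^2-2x'+\mu ,
$$
which has valuation one at $P$ and so is not a square in $K$. A root $x$ of \eqref{quad}
therefore has degree two over $K$. Since $x'=\phi_\l(x)$ lies in $\CC(\l,x)$, the degree of
$x$ over $\CC(\l)$ is $2D_n=D_{n+1}$. As $x$ is a root of the monic polynomial $G_{n+1}$ of
this degree, $G_{n+1}$ is irreducible.

For the second statement we show that, for even $n$, some root $\xi(\l)$ of $G_n$ is
holomorphic near $\l=1$ and satisfies $\xi(1)<0$. For $n=0$ take $\xi=-\sqrt\l$. Given such a
root of $G_n$, every solution $x(\l)$ of
$$
   \phi_{1-\l}(\phi_\l(x))=\xi(\l)
$$
is a root of $G_{n+2}$ by \eqref{Gn}. At $\l=1$ this equation is $x+1/x=4\xi(1)-2$. The right
hand side is smaller than $-2$, so there is a simple negative solution $x_0$. Moreover,
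$\phi_1(x_0)>2$, so that $\phi_{1-\l}(\phi_\l(x))$ is holomorphic near $(x_0,1)$. The implicit
function theorem gives the required root of $G_{n+2}$.
\end{proof}

\section{Negative curves on rational surfaces}

We now unfold. Throughout this section,
$$
   M=2^m,\qquad G=G_{2m},\qquad D=D_{2m}=2M^2,\qquad N=2M .
$$
All the numbers in $A_{2m}$ and $B_{2m}$ are multiples of $1/N$. The power substitution
\begin{equation}\label{unfold}
   \frac{\l}{1-\l}=t^N,\qquad\hbox{that is,}\qquad \l=\frac{t^N}{1+t^N},
\end{equation}
clears these denominators at $\l=0$ and at $\l=1$ simultaneously. Let
$\Gamma\subset\PP^1\times\PP^1$ be the closure of the zero set of
$$
   F(x,t):=(1+t^N)^{D/2}\,G\Big(x,\frac{t^N}{1+t^N}\Big).
$$

\begin{lem}\label{lem:Gamma}
$F$ is an irreducible polynomial of degree $D$ in $x$ and degree $ND/2$ in $t$. The geometric
genus $g$ of $\Gamma$ satisfies $2g-2\ge 2M^3-4M^2$.
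\end{lem}

\begin{proof}
By Lemma \ref{lem:infty}, $F$ is a polynomial of degree at most $ND/2$ in $t$. Its coefficient
of $x^D$ is $(1+t^N)^{D/2}$, which gives the two degrees. Its coefficient of $x^0$ does not
vanish where $t^N=-1$, because $\deg a_D=D/2$. Hence $F$ has no nonconstant factor that depends
on $t$ alone.

Let $K=\CC(\l,x)$ be the function field of $G$. At the unramified place of Proposition
\ref{prop:irred}, the function $(1-\l)/\l=t^{-N}$ has valuation one. By Eisenstein's criterion,
$t$ has degree $N$ over $K$. Thus $\CC(t,x)$ has degree $ND$ over $\CC(\l)$, and so degree $D$
over $\CC(t)$. It follows that $F$ is irreducible.

The normalization of $\Gamma$ covers the $t$-line with degree $D$. At each of the $N$ points
$t_0$ with $t_0^N=-1$, the function $\l$ has a simple pole. By Lemma \ref{lem:infty}, all
roots $x$ have order $-\frac12$ there, so every ramification index over $t_0$ is even. The
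fiber over $t_0$ therefore contributes at least $D/2$ to the Hurwitz formula, and
$$
   2g-2\ge-2D+ND/2=2M^3-4M^2 . \qedhere
$$
\end{proof}

\begin{thm}\label{thm:negative}
Let $M$ be a power of two. There is a surface $S$, obtained from $\PP^2$ by $7M$ successive
blow-ups of points, that contains a smooth irreducible curve $C$ with
$$
   C^2=-M^3 .
$$
The genus of $C$ is $M^3-2M^2+1$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:Gamma}, on $\PP^1\times\PP^1$ we have
\begin{equation}\label{start}
   \Gamma^2=ND^2=8M^5,\qquad \kappa\cdot\Gamma=-2D-ND=-4M^2-4M^3 .
\end{equation}
We blow up three kinds of chains, which lie over distinct values of $t$, and record the
multiplicities $m_k$ of the strict transforms of $\Gamma$.

\smallskip\noindent
{\it The point $(x,t)=(0,0)$.} We use the coordinates $z=x$ and $w=t$, and blow up the first
$2M-1$ points of the chain along $z=0$. Since $\l$ has order $N=2M$ in $t$, Proposition
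\ref{prop:orders}(1) shows that the roots of $F$ have the orders $1,3,\ldots,2M-1$ in $t$,
each $2M$ times. By Lemma \ref{lem:chain}, the multiplicities are $2M$ times the numbers
$$
   M,\ M-1,\ M-1,\ M-2,\ M-2,\ \ldots,\ 1,\ 1 .
$$
Hence
\begin{equation}\label{sum0}
   \sum m_k=2M^3,\qquad
   \sum m_k^2=4M^2\Big(M^2+2\sum_{i=1}^{M-1}i^2\Big)=\frac{8M^5+4M^3}{3}.
\end{equation}

\smallskip\noindent
{\it The point $(x,t)=(1,\infty)$.} We use $z=1-x$ and $w=1/t$, and blow up the first $M$
points of the chain along $z=0$. Here $1-\l=w^N/(1+w^N)$ has order $2M$ in $w$. By Proposition
\ref{prop:orders}(2), among the roots $z$ there are $M$ of order $0$, there are $2M$ of order
$j$ for each $1\le j\le M-1$, and there are $M$ of order at least $M$. Lemma \ref{lem:chain}
with $r=M$ gives $m_k=M(2M-2k+1)$ for $1\le k\le M$. Hence
\begin{equation}\label{sum1}
   \sum m_k=M^3,\qquad \sum m_k^2=M^2\sum_{i=1}^M(2i-1)^2=\frac{4M^5-M^3}{3}.
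\end{equation}

\smallskip\noindent
{\it The points $(x,t)=(\infty,t_0)$ with $t_0^N=-1$.} At each of these $2M$ points, $z=1/\l$
and $w=1/x$ are local coordinates, and we blow up the first two points of the chain along
$z=0$. The local equation of $\Gamma$ is
$$
   \sum_{k=0}^D z^{D/2}a_k(1/z)\,w^k=0 .
$$
By Lemma \ref{lem:infty}, it contains only monomials $z^iw^k$ with $2i+k\ge D$, and it
contains $z^{D/2}$. The multiplicity at the first point is therefore $D/2$. After we
substitute $z=w\zeta$ and divide by $w^{D/2}$, the monomial $z^iw^k$ has total degree
$2i+k-D/2\ge D/2$, with equality for $z^{D/2}$. So the multiplicity at the second point is
also $D/2=M^2$. These $4M$ blow-ups together give
\begin{equation}\label{suminf}
   \sum m_k=4M^3,\qquad \sum m_k^2=4M^5 .
\end{equation}

\smallskip
Let $S$ be the resulting surface and let $C$ be the strict transform of $\Gamma$, which is
irreducible. We have made $(2M-1)+M+4M=7M-1$ blow-ups. The blow-up of $\PP^1\times\PP^1$ at
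one point is the blow-up of $\PP^2$ at two points, so $S$ is obtained from $\PP^2$ by $7M$
blow-ups. From \eqref{start}--\eqref{suminf},
\begin{align*}
   C^2&=8M^5-\frac{8M^5+4M^3}{3}-\frac{4M^5-M^3}{3}-4M^5=-M^3,\\
   \kappa\cdot C&=-4M^2-4M^3+2M^3+M^3+4M^3=3M^3-4M^2 .
\end{align*}
Thus $C^2+\kappa\cdot C=2M^3-4M^2$, which is at most $2g-2$ by Lemma \ref{lem:Gamma}. Equality
must then hold in \eqref{adjunction}. Consequently $C$ is smooth and $g=M^3-2M^2+1$.
\end{proof}

The cancellation of the terms in $M^5$ has an interpretation in terms of cubature. The
multisets $A_{2m}$ and $B_{2m}$ are the nodes, repeated in proportion to their weights, of the
midpoint rule on $[0,1]$ and of the trapezoidal rule on $[0,\frac12]$. The sums of squares in
\eqref{sum0} and \eqref{sum1} are $\Gamma^2$ times the values that the corresponding product
rules assign to the mean of $\min\{a,b\}$. The exact means are $\frac13$ and $\frac16$, and
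\eqref{suminf} accounts for the remaining half of $\Gamma^2$. The self-intersection $-M^3$
comes entirely from the errors of the two rules.

\section{Harbourne constants}

The centers of the blow-ups in Theorem \ref{thm:negative} include infinitely near points,
whereas \eqref{HCP} asks for distinct points of the plane. The classical reduction to ordinary
singularities by quadratic transformations, due to M.~Noether, removes this difference. We
include the argument because we need to count the points that it introduces.

\begin{lem}\label{lem:Noether}
Let $S$ be obtained from $\PP^2$ by $s \ge 1$ successive blow-ups of points, and let $C\subset S$
be a smooth irreducible curve. Then there are an irreducible plane curve with only ordinary
singularities, and $3s$ distinct points that include all its singular points, such that its
degree $d$ and its multiplicities $m_i$ at these points satisfy $d^2-\sum m_i^2=C^2$.
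\end{lem}

\begin{proof}
For a birational morphism to $\PP^2$ from a surface containing $C$, call a point of the plane
\emph{good} if its preimage is a single $(-1)$-curve that is different from $C$ and meets $C$
transversally, possibly not at all. For $0\le k\le s$ we construct a surface $S_k$ by blowing
up $2k$ points of $S$ away from $C$, and a morphism $\pi_k:S_k\to\PP^2$ composed of $s+2k$
blow-ups, together with $3k$ good points. For $k=0$ we take the given morphism.

Let $k<s$. The $3k$ good points account for only $3k$ of the $s+2k$ blow-ups. Hence there is
another point $p\in\PP^2$ over which $\pi_k$ is not an isomorphism. Choose two general points
$q_1,q_2\in\PP^2$, and let $S_{k+1}$ be the blow-up of their preimages, which do not lie on $C$.
The map $S_{k+1}\to\PP^2$ factors through the blow-up $T$ of the plane at $p,q_1,q_2$. On $T$
we contract the strict transforms of the lines $pq_1$, $pq_2$ and $q_1q_2$, which gives another
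plane. Let $\pi_{k+1}$ be the composite morphism. It is composed of $s+2k+2$ blow-ups.

Since $q_1$ and $q_2$ are general, the three contracted curves avoid the finitely many points
of $T$ over which $S_{k+1}\to T$ is not an isomorphism. In particular, the previous $3k$ points
remain good. The lines of the plane, and the lines through $p$, define two linear systems on
$S_k$ without base points, and each of the three lines is a general member of one of them. By
Bertini's theorem, their strict transforms are different from $C$ and meet $C$ transversally.
They are therefore contracted to three new good points.

Finally, $\pi_s$ is the blow-up of $3s$ distinct good points. The curve $C$ is not contracted,
and its self-intersection has not changed. Since $C$ is smooth and transversal to the
exceptional curves, $\pi_s(C)$ has the required properties.
\end{proof}

\begin{thm}\label{thm:main}
For every power of two $M$, there are an irreducible plane curve $C_M$ with only ordinary
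singularities and a set $\CP_M\supset\Sing C_M$ of $21M$ distinct points such that
$$
   H(C_M,\CP_M)=-\frac{M^2}{21}.
$$
In particular, $H(\PP^2)=H_{\rm irr}(\PP^2)=-\infty$. Moreover, \eqref{cubic} holds for every
$s\ge21$ with a suitable such curve and a suitable set of $s$ distinct points.
\end{thm}

\begin{proof}
Lemma \ref{lem:Noether}, applied to the curve in Theorem \ref{thm:negative}, gives $21M$ points
with $d^2-\sum m_i^2=-M^3$. For $s\ge21$, choose the power of two $M$ with $21M\le s<42M$, and
add to $\CP_M$ any $s-21M$ further points that do not lie on $C_M$.
\end{proof}

Already $M=16$ gives $-256/21<-12$. Some authors take $\CP$ in \eqref{HCP} to be the set of
all singular points of the curve. This version of the constant is unbounded as well.

\begin{cor}
For every power of two $M\ge8$, we have $H(C_M,\Sing C_M)\le 1-M^2/21$.
\end{cor}

\begin{proof}
Removing from $\CP_M$ the points of multiplicity at most one raises $d^2-\sum m_i^2$ by at most
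$21M$. The result is at most $21M-M^3$, which is negative. In particular, $\Sing C_M$ is not
empty, and it has at most $21M$ points.
\end{proof}

For an arbitrary smooth projective surface $Y$, the constant $H(Y)$ is defined in the same way,
with $C^2$ in place of $d^2$. Pulling back by a finite map, as was done in \cite{R} for the
value $-4$, we obtain the following.

\begin{cor}
For every smooth complex projective surface $Y$, we have $H(Y)=-\infty$.
\end{cor}

\begin{proof}
Let $\pi:Y\to\PP^2$ be a finite morphism, of degree $e$. After a projective transformation, we
can assume that $\CP_M$ is disjoint from the branch locus of $\pi$ and that $C_M$ is not
contained in it. Then $\pi^*C_M$ is reduced and has self-intersection $ed^2$, where $d$ is the
degree of $C_M$. It has multiplicity $m_i$ at each of the $e$ preimages of the $i$-th point of
$\CP_M$. Hence $H(\pi^*C_M,\pi^{-1}\CP_M)=-M^2/21$.
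\end{proof}

We have made no attempt to optimize the constant $42$ in \eqref{cubic}, and we do not know
whether the exponent $3$ can be increased. The curves in Theorem \ref{thm:negative} have
self-intersection asymptotic to $-g$, on surfaces whose Picard number is about $7g^{1/3}$. A
counterexample to the bounded negativity conjecture would require the Picard number to stay
bounded, and our construction does not achieve this.

\end{document}
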